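# Inverse regression for convex events: a junta theorem for convex influences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how many linear functionals of a standard Gaussian vector are needed to predict whether it falls in a given convex set. We show that the answer is controlled by the trace of the second order inverse regression matrix of this event. As a consequence, every symmetric convex set of total convex influence $I$ is $\varepsilon$-close to a symmetric convex set depending on $2^{O(I/\varepsilon)}$ directions. This is the Gaussian analogue of Friedgut's junta theorem conjectured by De, Nadimpalli and Servedio, and the order of the exponent is optimal. We also obtain the sharp Kahn–Kalai–Linial inequality for convex influences, a dimension-free converse to the principles of Tail Inverse Regression, and superconcentration of every norm in the $\ell$-position.

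## 1. Introduction

Many events of interest have the form $\{h(Z)>y\}$, where $Z$ is a standard Gaussian vector in $\mathbb R^n$ and $h$ is convex. The function $h$ may be a norm, the largest of many losses, or the supremum of a Gaussian process. When $n$ is large, one would like to predict such an event from a few linear combinations of the coordinates. This is not always possible, since a Euclidean ball of probability $1/2$ requires a number of directions proportional to $n$. In this paper we show that a single moment of the event bounds the number of directions needed, whatever the dimension.

**Influences and juntas.** Friedgut (1998) proved that a Boolean function of total influence $I$ is $\varepsilon$-close to a function of $2^{O(I/\varepsilon)}$ variables. De, Nadimpalli and Servedio (2022) introduced a notion of influence for a symmetric convex set $K\subset\mathbb R^n$. For a unit vector $\theta$ and an orthonormal basis $(\theta_i)$, they set
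$$
\mathrm{Inf}_\theta[K]=\tfrac1{\sqrt2}\,\mathbb E\big[\mathbf 1_K(Z)(1-\langle\theta,Z\rangle^2)\big],\qquad I[K]=\sum_{i=1}^n\mathrm{Inf}_{\theta_i}[K]. \tag{1.1}
$$
They proved an analogue of the inequality of Kahn, Kalai and Linial (1988), with the square root of a logarithm in place of the logarithm, and gave partial results towards Friedgut's theorem. They conjectured the full analogue: $K$ should agree, outside a set of probability $\varepsilon$, with a symmetric convex set depending on $2^{O(I[K]/\varepsilon)}$ directions. To our knowledge this conjecture has remained open.

The closest dimension-free results concern sparsification. De, Nadimpalli, O'Donnell and Servedio (2024) approximate Gaussian suprema, norms and intersections of halfspaces of bounded width by objects of doubly exponential size. Nadimpalli (2026) lowers the size for suprema to $\exp(O(\varepsilon^{-2}))$. These bounds do not give the linear exponent $I/\varepsilon$. The geometric influences of Keller, Mossel and Sen (2012), and the junta theorem of Bouyrie (2017), concern a different quantity attached to a fixed basis. The results in these two paragraphs are quoted from memory, and none of our proofs uses them.

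**Inverse regression above a threshold.** Our starting point is Tail Inverse Regression (TIREX), due to Aghbalou, Portier, Sabourin and Zhou (2024). It builds on Li (1991) and Cook and Weisberg (1991); see also the survey by Engelke, Gnecco and Sabourin (2026). The idea is to condition the covariates on an exceedance $\{Y>y\}$ and to read the relevant directions from their first two moments. A subspace is then judged by the $L^1$ error that it induces in predicting the exceedance. Aghbalou et al. show, under suitable assumptions, that the limits of these moments lie in every subspace that is sufficient in this sense.

The influences (1.1) are, up to normalization, the quadratic form of the second order TIREX matrix of the event $\{Z\notin K\}$. The conjecture thus asks for a converse to the TIREX principles: inverse moments should certify that a small subspace is nearly sufficient. We prove it by revealing $Z$ in stages and computing the two inverse moments of the unrevealed part at each stage. The derivatives of the first moments are controlled by the second moments, and summing this control over all stages costs only a constant factor.

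**Contributions and outline.** Section 2 collects the necessary background. Section 3 states the junta theorem (Theorem 1), which holds for bounded log-concave functions without any symmetry, and deduces the conjecture (Corollary 1). Section 4 contains the proof. In Section 5 we show that the subspace computed by TIREX is itself nearly sufficient (Theorem 2, Corollary 2). This gives the sharp Kahn–Kalai–Linial inequality (Corollary 3). It also removes the unconditionality assumption from the superconcentration theorem of Tikhomirov (2018) (Corollary 4). Two technical lemmas are proved in the supplementary material, which follows the references.

## 2. Background: inverse moments and Gaussian inequalities

Throughout, $\gamma$ is the standard Gaussian measure, $Z\sim\gamma$, and $c,C,C_0,C_1,\dots$ are positive absolute constants. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_{\rm op}$, $\|\cdot\|_F$, $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms. The orthogonal projector onto a subspace $V$ is $P_V$.

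**Definition 1 (inverse moments).** A function $f:\mathbb R^n\to[0,1]$ is *admissible* if it is log-concave and $\alpha=\mathbb Ef(Z)>0$. Let $X$ have density $f/\alpha$ with respect to $\gamma$. We set
$$
m=\mathbb EX,\qquad \Sigma=\mathrm{Cov}(X),\qquad A=I_n-\Sigma,\qquad \kappa=\mathrm{tr}A .
$$
The *loss* of a subspace $V$ is $\Delta(f,V)=\mathbb E\,\mathrm{Var}(f(Z)\mid P_VZ)$.

If $f=\mathbf 1_K$ with $K$ symmetric and convex, then $m=0$, $\mathrm{Inf}_\theta[K]=\alpha\,\theta^\top A\theta/\sqrt2$ and $I[K]=\alpha\kappa/\sqrt2$.

Let $O_sf(x)=\mathbb Ef(e^{-s}x+\sqrt{1-e^{-2s}}\,Z)$ be the Ornstein–Uhlenbeck semigroup. We use the following classical facts.

- **(F1)** Marginals of log-concave functions are log-concave (Prékopa, 1973).
- **(F2)** If $X$ has Lebesgue density $e^{-W}$ with $\nabla^2W\succ0$, then $\mathrm{Var}\,h(X)\le\mathbb E\langle(\nabla^2W)^{-1}\nabla h,\nabla h\rangle(X)$ (Brascamp and Lieb, 1976). By approximation, $A\succeq0$ for every admissible $f$.
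- **(F3)** Under $\gamma$ one has $\mathrm{Var}\,h\le\mathbb E|\nabla h|^2$, $\ \mathbb E|h-\mathbb Eh|\le2\,\mathbb E|\nabla h|$ and $\mathrm{Ent}(h^2)\le2\,\mathbb E|\nabla h|^2$ (see Bakry, Gentil and Ledoux, 2014). By Jensen's inequality, the last bound gives $\mathbb Eh^2\,\log(1/p)\le2\,\mathbb E|\nabla h|^2$ whenever $\gamma(h\ne0)\le p$.
- **(F4)** A real log-concave variable $\xi$ satisfies $(\mathbb E\xi^2)^{1/2}\le C\,\mathbb E|\xi|$. For any norm, $(\mathbb E\|Z\|^2)^{1/2}\le C\,\mathrm{Med}\|Z\|$ (Borell, 1974).
- **(F5)** For convex $K$, $\ \mathbb E|\mathbf 1_K-O_s\mathbf 1_K|\le C\sqrt s\,\gamma^+(K)$, where $\gamma^+$ is the Gaussian perimeter (Ledoux, 1994).

We call $f$ *regular* if $f=O_sf_0$ with $f_0$ admissible and $s>0$. Such an $f$ is admissible, positive and smooth, with bounded derivatives. By (F1) and differentiation of the Gaussian kernel,
$$
0\preceq\nabla^2(-\log f)\preceq(e^{2s}-1)^{-1}I_n. \tag{2.1}
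$$
Passing from $f_0$ to $O_sf_0$ replaces $X$ by $e^{-s}X+\sqrt{1-e^{-2s}}\,Z$, with $Z$ independent of $X$. It therefore replaces $(\alpha,m,A)$ by $(\alpha,e^{-s}m,e^{-2s}A)$.

## 3. Nearly sufficient subspaces

### 3.1. Main result

**Theorem 1 (junta theorem).** *Let $f$ be admissible. For every integer $J\ge0$ there is a subspace $V$, spanned by $m$ and at most $J$ other vectors, such that*
$$
\Delta(f,V)\le\frac{C\,\alpha\kappa}{\log(J+2)} .
$$

**Corollary 1 (Friedgut's theorem for convex influences).** *Let $K\subset\mathbb R^n$ be symmetric and convex, and let $\varepsilon>0$. There are a subspace $V$ of dimension at most $\exp(C\,I[K]/\varepsilon)$ and a symmetric convex set $K'$ such that $\mathbf 1_{K'}(x)$ depends only on $P_Vx$ and $\gamma(K\triangle K')\le\varepsilon$.*

*Proof.* We may assume $\gamma(K)>0$. Apply Theorem 1 to $f=\mathbf 1_K$ with $J=\lfloor\exp(2C\alpha\kappa/\varepsilon)\rfloor$, and recall that $m=0$. The function $p(z)=\mathbb P(Z\in K\mid P_VZ=z)$ is even, and it is log-concave by (F1). Hence $K'=\{x:p(P_Vx)\ge1/2\}$ is symmetric and convex. Moreover
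$$
\gamma(K\triangle K')=\mathbb E\min(p,1-p)\le2\,\mathbb E\,p(1-p)=2\Delta(f,V)\le\varepsilon .\qquad\square
$$

### 3.2. Example and discussion

**Remark 1 (the exponent is optimal).** Let $\varepsilon\le1/8$, let $n\ge\varepsilon^{-2}$ be large, and let $K=[-a,a]^n$ have measure $\alpha=1-4\varepsilon$. Then $a^2\asymp\log n$, each facet has Gaussian perimeter of order $\varepsilon a/n$, and $I[K]\asymp\varepsilon\log n$.

Let $V$ have dimension $J$ and define $p$ as above. With $(\theta_i)$ the canonical basis, the $L^1$ inequality in (F3) gives
$$
\mathbb E|p-\alpha|\le\frac{C\varepsilon a}{n}\sum_i|P_V\theta_i|\le C\varepsilon a\sqrt{J/n}.
$$
A set depending only on $P_Vx$ has error at least $\mathbb E\min(p,1-p)\ge4\varepsilon-\mathbb E|p-\alpha|$. An error of at most $\varepsilon$ therefore forces $J\ge cn/\log n\ge\exp(c\,I[K]/\varepsilon)$.

## 4. Multiscale inverse regression

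### 4.1. Framework and notations

In Sections 4.1 and 4.2, $f=e^{-\varphi}$ is regular, $V$ is a proper subspace containing $m$, and $Q=I_n-P_V$.

Let $\sigma_j=2^{-j/2}$. Let $z,y_1,y_2,\dots$ be independent standard Gaussian vectors, with $z$ in $V$ and the $y_i$ in $V^\perp$. For $j\ge1$ write
$$
Z=z+\sum_{i\ge1}\sigma_iy_i,\qquad Z_j=z+\sum_{i\le j}\sigma_iy_i,\qquad R_j=\frac{Z-Z_j}{\sigma_j}.
$$
The part revealed at stage $j$ is $\Xi_j=(z,y_1,\dots,y_j)$, and we denote its dimension by $d_j$. The remainder $R_j$ is standard Gaussian in $V^\perp$ and independent of $\Xi_j$. We have $Z_j=\Lambda_j\Xi_j$ for a matrix $\Lambda_j$ with $\Lambda_j\Lambda_j^\top\preceq I_n$. This construction is a discrete form of stochastic localization (Eldan, 2013).

Define $f_j(x)=\mathbb Ef(x+\sigma_jR_j)$, $\ \varphi_j=-\log f_j$ and $H_j=\nabla^2\varphi_j(Z_j)$. The function $\varphi_j$ is convex by (F1). Its Hessian is a weighted mean of $\nabla^2\varphi$ minus a covariance matrix, so it is bounded.

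A star refers to the probability measure with density $f(Z)/\alpha$. Under this measure $Z$ is distributed as $X$, and $\Xi_j$ has density $f_j(Z_j)/\alpha$ with respect to its Gaussian law. Gaussian integration by parts gives the two inverse moments of the remainder:
$$
u_j:=\mathbb E^*[R_j\mid\Xi_j]=-\sigma_jQ\nabla\varphi_j(Z_j),\qquad \mathrm{Cov}^*(R_j\mid\Xi_j)=Q-\sigma_j^2QH_jQ. \tag{4.1}
$$
In particular $\sigma_j^2QH_jQ\preceq I_n$. Differentiating $f_j$ under the expectation also gives
$$
u_j=-\sigma_j\,\mathbb E^*[Q\nabla\varphi(Z)\mid\Xi_j]. \tag{4.2}
$$

The Gaussian vectors $\Xi_j-\Lambda_j^\top Z$ and $R_j-\sigma_jQZ$ are independent of $Z$. The change of measure preserves their laws and this independence. It follows that
$$
\mathrm{tr}\,\mathrm{Cov}^*(\Xi_j)\ge d_j-\kappa,\qquad \mathbb E^*u_j=\sigma_jQm=0,\qquad \mathrm{Cov}^*(R_j)=Q-\sigma_j^2QAQ. \tag{4.3}
$$
Likewise $y_{j+1}-R_j/\sqrt2$ is independent of $(\Xi_j,R_j)$, so that
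$$
\mathbb E^*[y_{j+1}\mid\Xi_j]=u_j/\sqrt2. \tag{4.4}
$$

### 4.2. Intermediate results

The first lemma says that a vector field whose values are spread over many directions must have large derivatives. It plays the role of the logarithmic Sobolev inequality in the approach of Falik and Samorodnitsky (2007) to Boolean influences, and it needs no preferred basis. The proof is in Section A.

**Lemma 1 (entropy of a vector field).** *Let $F:\mathbb R^d\to\mathbb R^n$ be bounded and belong to $W^{1,2}(\gamma)$. Let $M=\mathbb E|F|^2$, and suppose that $\mathbb E\,FF^\top\preceq\lambda I_n$ with $\lambda>0$. Then*
$$
M\log(1+M/\lambda)\le5M+6\,\mathbb E\big[|F|\,\|DF\|_*\big]+16\,\mathbb E\|DF\|_F^2 .
$$

To apply Lemma 1 we express $\Xi_j$ as a function of a Gaussian vector. Recall that the Knothe map from $\gamma$ to a measure $\mu$ is the map pushing $\gamma$ to $\mu$ whose $i$-th coordinate depends only on $x_1,\dots,x_i$ and increases with $x_i$. The next lemma is a triangular version of a Sobolev estimate of Kolesnikov (2013). We give a direct proof in Section B.

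**Lemma 2 (derivative of the Knothe map).** *Let $\mu=g\gamma$ be a probability measure on $\mathbb R^d$. Assume that $g$ is positive, bounded and smooth with bounded derivatives, and that $H=\nabla^2(-\log g)$ is bounded and positive semidefinite. Then the Knothe map $T$ from $\gamma$ to $\mu$ satisfies*
$$
\mathbb E\|DT\|_F^2+\mathbb E\,\mathrm{tr}\big(DT^\top H(T)\,DT\big)\le d .
$$

Fix $L\ge1$. Let $T$ be the Knothe map onto the starred law of $\Xi_{L+1}$, with the blocks ordered as $z,y_1,\dots,y_{L+1}$. Its first $d_j$ coordinates form the Knothe map onto the starred law of $\Xi_j$. For $1\le j\le L$ let $v_j=u_j\circ T$, and put
$$
U_j=\mathbb E|v_j|^2,\qquad D_j=\mathbb E\|Dv_j\|_F^2,\qquad N_j=\mathbb E\|Dv_j\|_* .
$$

**Lemma 3 (derivatives of the inverse moments).** *For $1\le j\le L$,*
$$
U_j\le D_j\le\kappa,\qquad N_j\le\sigma_j\kappa+\sqrt{\kappa U_j}.
$$
*In addition $\sum_{j=1}^L(D_j-U_j)\le2\kappa$.*

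*Proof.* Let $T_{\le j}$ denote the first $d_j$ coordinates of $T$, and let $\Gamma_j=\Lambda_jDT_{\le j}$. The Poincaré inequality and (4.3) give $\mathbb E\|DT_{\le j}\|_F^2\ge d_j-\kappa$. Lemma 2 then yields
$$
\mathbb E\|H_j^{1/2}\Gamma_j\|_F^2\le\kappa, \tag{4.5}
$$
where $H_j$ is composed with $T$. By (4.1),
$$
Dv_j=-(\sigma_jQH_j^{1/2})(H_j^{1/2}\Gamma_j).
$$
The first factor has operator norm at most one, so $D_j\le\kappa$. Since $v_j$ is centered, the Poincaré inequality gives $U_j\le D_j$.

The law of total covariance for $R_j$, together with (4.1) and (4.3), gives
$$
\mathbb E\|\sigma_jQH_j^{1/2}\|_F^2=\sigma_j^2\,\mathrm{tr}(QAQ)+U_j\le\sigma_j^2\kappa+U_j .
$$
The nuclear norm of a product is at most the product of the Frobenius norms. The bound on $N_j$ therefore follows from (4.5) and the Cauchy–Schwarz inequality.

For a vector-valued function $h$ with Hermite coefficients $\hat h_\beta$, let
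$$
\delta(h)=\mathbb E\|Dh\|_F^2-\mathrm{tr}\,\mathrm{Cov}(h)=\sum_{\beta\ne0}(|\beta|-1)\,|\hat h_\beta|^2 .
$$
This quantity is nonnegative and additive over the coordinates of $h$. It does not increase when $h$ is replaced by its conditional expectation given some of the variables. By Lemma 2 and (4.3), $\delta(T)\le\kappa$. By (4.4), $v_j/\sqrt2$ is the conditional expectation of the $y_{j+1}$-block of $T$ given the first $d_j$ variables. Hence $\frac12\sum_j\delta(v_j)\le\kappa$, which is the last claim. $\square$

The last lemma bounds the gradient of $\varphi$ in terms of $\kappa$.

**Lemma 4 (gradient bound).** *For regular $f$, $\ \mathbb E\big|\Sigma^{1/2}(\nabla\varphi(X)+m)\big|\le C\kappa$.*

*Proof.* Integration by parts gives $\mathbb E\nabla\varphi(X)=-m$ and $\mathbb E\langle\nabla\varphi(X),X-m\rangle=\kappa$. Let $X'$ be an independent copy of $X$. By convexity the variable
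$$
\zeta=\varphi(X')-\varphi(X)-\langle\nabla\varphi(X),X'-X\rangle
$$
is nonnegative, and its mean is $\kappa$. Moreover
$$
\zeta-\mathbb E[\zeta\mid X]-\mathbb E[\zeta\mid X']+\mathbb E\zeta=-\langle\nabla\varphi(X)+m,\,X'-m\rangle .
$$
The right-hand side thus has $L^1$ norm at most $4\kappa$. We conclude by applying (F4) conditionally on $X$. $\square$

### 4.3. Proof of the junta theorem

**Proposition 1 (discarding weak directions).** *Let $f$ be regular, let $V$ contain $m$, and let $\ell>0$. Suppose that, for every unit vector $\theta\in V^\perp$,*
$$
\mathbb E|Q\nabla\varphi(X)|\le C_0\kappa,\qquad \mathbb E|\langle\theta,\nabla\varphi(X)\rangle|\le C_0\kappa e^{-\ell}. \tag{4.6}
$$
*Then $\Delta(f,V)\le C\alpha\kappa/\ell$, where $C$ depends only on $C_0$.*

*Proof.* For $h$ with values in $[0,1]$, (F3) gives
$$
\mathrm{Var}\,h\le\mathbb E|h-\mathbb Eh|\le2\,\mathbb E|\nabla h|. \tag{4.7}
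$$
Applied conditionally on $P_VZ$, this yields $\Delta(f,V)\le2C_0\alpha\kappa$. We also have $\Delta(f,V)\le\mathbb Ef^2\le\alpha$. We may therefore assume that $\kappa>0$ and $\ell\ge C_1\max(1,\kappa)$, with $C_1$ large in terms of $C_0$. Take $L=\lceil2\log_2\ell\rceil$, so that $\sigma_L\le1/\ell$. For $b\ge1$ let
$$
M_j(b)=\mathbb E\min(|v_j|,b)^2 .
$$

**Decomposition of the loss.** The sequence $f_j(Z_j)=\mathbb E[f(Z)\mid\Xi_j]$ is a martingale started at $\mathbb E[f(Z)\mid z]$. By the Poincaré inequality in $y_j$, its $j$-th increment has second moment at most
$$
\sigma_j^2\,\mathbb E|Q\nabla f_j(Z_j)|^2=\alpha\,\mathbb E^*\big[f_j(Z_j)\,|u_j|^2\big].
$$
Since $f\le1$, the starred law of $R_j$ given $\Xi_j$ has Gaussian density ratio at most $1/f_j(Z_j)$. Jensen's inequality gives
$$
e^{|u_j|^2}\le\mathbb E^*\big[e^{\langle u_j,R_j\rangle}\mid\Xi_j\big]\le e^{|u_j|^2/2}/f_j(Z_j).
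$$
Hence $f_j(Z_j)|u_j|^2\le|u_j|^2e^{-|u_j|^2/2}\le\min(|u_j|,1)^2$. Next, (4.7) applied in the variable $R_L$ gives $\mathbb E(f(Z)-f_L(Z_L))^2\le2\sigma_LC_0\alpha\kappa$. Altogether,
$$
\Delta(f,V)\le\alpha\sum_{j=1}^LM_j(1)+\frac{2C_0\alpha\kappa}{\ell}. \tag{4.8}
$$

**Truncated inverse moments.** Let $1\le b\le\ell$, and let $F$ be the projection of $v_j$ onto the centered ball of radius $b$. This projection is $1$-Lipschitz, so the singular values of $DF$ are dominated by those of $Dv_j$. The field $F$ takes values in $V^\perp$. For a unit vector $\theta\in V^\perp$, (4.2) and (4.6) give
$$
\mathbb E\langle\theta,F\rangle^2\le b\,\mathbb E^*|\langle\theta,u_j\rangle|\le\lambda:=C_0\,\ell\,\kappa e^{-\ell}.
$$
If $M_j(b)\ge\kappa e^{-\ell/2}$, then $\log(1+M_j(b)/\lambda)-5\ge\ell/4$ because $C_1$ is large. Lemma 1 therefore gives, in all cases,
$$
M_j(b)\le\kappa e^{-\ell/2}+\frac{64}{\ell}\,(bN_j+D_j). \tag{4.9}
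$$

**Summation over the stages.** First take $b=\ell^{3/4}$. Lemma 3 gives $D_j\le\kappa$ and $N_j\le2\kappa$, so $M_j(b)\le C\kappa\ell^{-1/4}$. By Chebyshev's inequality,
$$
\gamma(|v_j|>b)\le\kappa\ell^{-3/2}\le\ell^{-1/2}.
$$
The last statement of (F3), applied to $h=(|v_j|-b)_+$, gives $\mathbb Eh^2\le4D_j/\log\ell$. Since $|v_j|=\min(|v_j|,b)+h$, we obtain
$$
U_j\le C\kappa\ell^{-1/4}+\frac{8D_j}{\log\ell}.
$$
Write $D_j=U_j+(D_j-U_j)$ and use $\log\ell\ge16$ to absorb the term in $U_j$. Summing over $j$ and applying Lemma 3,
$$
\sum_{j=1}^LU_j\le CL\kappa\ell^{-1/4}+\frac{32\kappa}{\log\ell}\le\frac{C\kappa}{L}.
$$
Lemma 3 and the Cauchy–Schwarz inequality now give
$$
\sum_{j=1}^LD_j\le C\kappa,\qquad \sum_{j=1}^LN_j\le\kappa\sum_{j\ge1}\sigma_j+\Big(\kappa L\sum_{j=1}^LU_j\Big)^{1/2}\le C\kappa .
$$

**Conclusion.** Summing (4.9) with $b=1$ gives $\sum_jM_j(1)\le L\kappa e^{-\ell/2}+C\kappa/\ell\le C\kappa/\ell$. The result follows from (4.8). $\square$

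*Proof of Theorem 1.* Suppose first that $f$ is regular. If $\kappa\ge(J+1)/4$, the claim follows from $\Delta(f,V)\le\alpha$. Otherwise $A$ has at most $J/2$ eigenvalues larger than $1/2$. Let $V_1$ be spanned by the corresponding eigenvectors and by $m$, and put $Q_1=I_n-P_{V_1}$. Then $\Sigma\succeq Q_1/2$ and $Q_1m=0$. By Lemma 4, the vector $w=Q_1\nabla\varphi(X)$ satisfies $\mathbb E|w|\le C\kappa$.

The matrix $\mathcal G=\mathbb E[ww^\top/|w|]$, with $0/0=0$, is positive semidefinite and has trace $\mathbb E|w|$. Let $V$ be spanned by $V_1$ and the $\lfloor J/2\rfloor$ leading eigenvectors of $\mathcal G$. For a unit vector $\theta\in V^\perp$,
$$
\mathbb E|\langle\theta,\nabla\varphi(X)\rangle|=\mathbb E|\langle\theta,w\rangle|\le\big(\mathbb E|w|\;\theta^\top\mathcal G\theta\big)^{1/2}\le\frac{C\kappa}{\sqrt{J+2}} .
$$
Thus (4.6) holds with $\ell=\frac12\log(J+2)$, and Proposition 1 applies.

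For a general $f$, apply this case to $O_sf$. The map $f\mapsto\Delta(f,V)^{1/2}$ is $1$-Lipschitz on $L^2(\gamma)$ for every $V$, and $O_sf\to f$ as $s\to0$. If $\kappa>0$, it suffices to take $s$ small and to double the constant. If $\kappa=0$, Lemma 4 shows that $O_sf$ is log-affine. Being bounded, it is constant, and so is $f$. $\square$

## 5. The inverse regression subspace

The subspace in Theorem 1 was built from gradients. We now show that it can be replaced by a subspace computed from $m$ and $A$ alone.

### 5.1. Main result

**Theorem 2 (sufficiency of inverse moments).** *Let $f$ be admissible and equal to $1$ on the open centered ball of radius $r\in(0,1]$. Let $V$ contain $m$, and let $\lambda>0$ be such that $\theta^\top A\theta\le\lambda$ for all unit vectors $\theta\in V^\perp$. Then*
$$
\Delta(f,V)\le\frac{C\,\alpha\kappa}{\log(2+r^2\kappa/\lambda)} .
$$

*Proof.* Let $s>0$ and $g=O_sf=e^{-\psi}$.

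**Smoothing error.** For $0<t<1$ the convex set $K_t=\{f>t\}$ contains the ball of radius $r$. Its outer normal $\nu$ therefore satisfies $\langle x,\nu(x)\rangle\ge r$. The divergence theorem gives $r\gamma^+(K_t)\le\mathbb E[\mathbf 1_{K_t}(Z)(n-|Z|^2)]$. Integrating over $t$ and using (F5),
$$
\mathbb E(f-g)^2\le\mathbb E|f-g|\le\frac{C\sqrt s}{r}\,\alpha(\kappa-|m|^2)\le\frac{C\sqrt s}{r}\,\alpha\kappa. \tag{5.1}
$$

**Directional derivatives.** Let $X_s$ have law $g\gamma/\alpha$, and let $H=\nabla^2\psi(X_s)$. For a unit vector $\theta\in V^\perp$ put $\xi=\langle\theta,X_s\rangle$ and $\eta=\partial_\theta\psi(X_s)$. Then $\mathbb E\xi=0$ and $1-\mathbb E\xi^2\le\lambda$. Integration by parts gives
$$
\mathbb E\eta=0,\qquad \mathbb E\xi\eta=1-\mathbb E\xi^2,\qquad \mathbb E\,\theta^\top H\theta=\mathbb E\xi\eta+\mathbb E\eta^2 .
$$
By (F2) and (2.1),
$$
\mathbb E\eta^2\le\mathbb E\,\theta^\top H(I_n+H)^{-1}H\theta\le e^{-2s}\,\mathbb E\,\theta^\top H\theta\le e^{-2s}(\lambda+\mathbb E\eta^2).
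$$
Hence $\mathbb E\eta^2\le\lambda/(2s)$. Since $g\le1$, it follows that
$$
\mathbb E(\partial_\theta g(Z))^2\le\frac{\alpha\lambda}{2s}. \tag{5.2}
$$

**Conclusion.** Let $V_J$ be the subspace of Theorem 1, and put $V'=V+V_J$. Since $m\in V$, we have $\dim V'\le\dim V+J$. The contraction $O_s$ commutes with conditioning on $P_{V'}Z$, so $\Delta(g,V')\le\Delta(f,V_J)$. The Poincaré inequality on $V'\cap V^\perp$ and (5.2) give $\Delta(g,V)\le\Delta(g,V')+J\alpha\lambda/(2s)$. Combining this with (5.1),
$$
\Delta(f,V)\le C\alpha\kappa\Big(\frac{\sqrt s}{r}+\frac1{\log(J+2)}\Big)+\frac{J\alpha\lambda}{s}.
$$
Let $\omega=r^2\kappa/\lambda$. If $\omega\ge1$, take $J=\lfloor\omega^{1/4}\rfloor$ and $\sqrt s=r\omega^{-1/4}$. Otherwise take $J=0$ and $\sqrt s=r$. $\square$

### 5.2. Consequences

Let $Y=h(Z)$ with $h$ quasi-convex, and let $p=\mathbb P(Y>y)\in(0,1/4]$. The first and second order TIREX quantities at level $y$ are
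$$
c_y=\mathbb E[Z\mid Y>y],\qquad B_y=\mathbb E[ZZ^\top-I_n\mid Y>y].
$$
Set $S_y=B_y+\frac p{1-p}\,c_yc_y^\top$.

**Corollary 2 (converse to the TIREX principles).** *The matrix $S_y$ is positive semidefinite. If $V$ is spanned by $c_y$ and the $J$ leading eigenvectors of $S_y$, then*
$$
\frac{\mathbb E\,\big|\mathbb P(Y>y\mid Z)-\mathbb P(Y>y\mid P_VZ)\big|}{\mathbb P(Y>y)}\le\frac{C\,\mathrm{tr}\,S_y}{\log(J+2)} .
$$

The left-hand side is the tail conditional independence criterion of Aghbalou et al. (2024), evaluated at a fixed threshold.

*Proof.* Let $f=\mathbf 1\{h\le y\}$. A convex set of measure at least $3/4$ contains the ball of radius $2/3$, since otherwise it would lie in a halfspace of smaller measure. From $\mathbb EZ=0$ and $\mathbb EZZ^\top=I_n$ we get $\alpha m=-pc_y$ and $\alpha A=pS_y$. Theorem 2 thus applies with $\lambda=\kappa/(J+1)$. The numerator on the left equals $2\Delta(f,V)$. $\square$

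**Corollary 3 (sharp Kahn–Kalai–Linial inequality).** *Let $K$ be symmetric and convex, with $v=\mathrm{Var}\,\mathbf 1_K(Z)>0$ and $\delta=\max_\theta\mathrm{Inf}_\theta[K]$. Then*
$$
I[K]\ge c\,v\log(2+v/\delta).
$$

*Proof.* Let $\lambda=\|A\|_{\rm op}$, so that $\kappa/\lambda=I[K]/\delta$. We claim that $v\le C\alpha\kappa/\log(2+\kappa/\lambda)$. If $\lambda>1/2$, this follows from $v\le\alpha$ and $\kappa>1/2$. If $\lambda\le1/2$, then for every unit vector $\theta$,
$$
\sup_{x\in K}\langle\theta,x\rangle^2\ge\theta^\top\Sigma\theta\ge1/2 .
$$
So $K$ contains the open ball of radius $1/\sqrt2$, and the claim is Theorem 2 with $V=\{0\}$.

The claim reads $I[K]\ge cv\log(2+I[K]/\delta)$. In particular $I[K]\ge cv$, and inserting this bound in the logarithm gives the result. $\square$

The cubes of Remark 1 show that the logarithm cannot be improved.

Finally, let $\|\cdot\|$ be a norm on $\mathbb R^n$, and let $B(t)=\mathbb E[(ZZ^\top-I_n)\mathbf 1\{\|Z\|>t\}]$. This is the matrix $\alpha A$ of the indicator of $\{\|x\|\le t\}$, so it is positive semidefinite. Aggregating over thresholds, define
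$$
S=\int_0^\infty2tB(t)\,dt=\mathbb E\big[\|Z\|^2(ZZ^\top-I_n)\big],\qquad \varrho=\frac{\mathrm{tr}\,S}{\|S\|_{\rm op}} .
$$
The norm is in the *$\ell$-position* if the identity minimizes $\mathbb E\|\Lambda Z\|^2$ among matrices $\Lambda$ of determinant one. The first order condition then says that $S$ is a multiple of $I_n$, so that $\varrho=n$.

**Corollary 4 (superconcentration of norms).** *For every norm and every $\varepsilon\in(0,1/2]$,*
$$
\mathbb P\Big(\big|\,\|Z\|-\mathrm{Med}\|Z\|\,\big|>\varepsilon\,\mathrm{Med}\|Z\|\Big)\le C\varrho^{-c\varepsilon}.
$$
*In the $\ell$-position the right-hand side is $Cn^{-c\varepsilon}$.*

*Proof.* Normalize the median to $1$. Then $\mathrm{tr}\,S=2\,\mathbb E\|Z\|^2\le C$ by (F4). The unit ball of the norm has measure $1/2$, so by comparison with a slab it contains the Euclidean ball of radius $2/3$. Let $\delta=C_2/\log\varrho$. We may assume that $\varrho$ is large, and in particular that $\delta\le1/4$.

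For $t\in[1/2,3/2]$ put $\pi=\mathbb P(t<\|Z\|\le t+\delta)$ and
$$
f(x)=\frac1\delta\int_t^{t+\delta}\mathbf 1\{\|x\|\le s\}\,ds .
$$
This function is even and admissible, and it equals $1$ on the Euclidean ball of radius $1/3$. Its inverse moments satisfy
$$
\alpha A=\frac1\delta\int_t^{t+\delta}B(s)\,ds\preceq\frac S\delta\preceq\frac{C}{\delta\varrho}I_n,\qquad \alpha\kappa=-\mathbb E\langle Z,\nabla f(Z)\rangle\le\frac{2\pi}\delta .
$$
Apply Theorem 2 with $V=\{0\}$. Since $x\mapsto x/\log(2+ax)$ is increasing for every $a>0$,
$$
\mathbb P(\|Z\|\le t)\,\mathbb P(\|Z\|>t+\delta)\le\mathrm{Var}f(Z)\le\frac{C\pi}{\delta\log(2+c\pi\varrho)}\le\frac\pi4+C\varrho^{-1/3}.
$$
For the last step, treat $\pi\ge\varrho^{-1/2}$ and $\pi<\varrho^{-1/2}$ separately, and take $C_2$ large.

For $t\ge1$ this gives
$$
\mathbb P(\|Z\|>t+\delta)\le\tfrac12\,\mathbb P(\|Z\|>t)+C\varrho^{-1/3}.
$$
For $t+\delta\le1$ it gives
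$$
\mathbb P(\|Z\|\le t)\le\tfrac12\,\mathbb P(\|Z\|\le t+\delta)+C\varrho^{-1/3}.
$$
Iterating each inequality $\lfloor\varepsilon/\delta\rfloor$ times from the median completes the proof. $\square$

**Remark 2 (random Euclidean sections).** Tikhomirov (2018) proved the bound of Corollary 4 in the $\ell$-position for norms with a $1$-unconditional basis. Paouris and Valettas (2018) proved that every norm has some linear image satisfying such a bound. Corollary 4 shows that the $\ell$-position always works. By the usual net argument, a random subspace of dimension $c\varepsilon\log n/\log(1/\varepsilon)$ of any normed space in the $\ell$-position is $(1+\varepsilon)$-Euclidean with probability at least $1-Cn^{-c\varepsilon}$.

## References

Aghbalou, A., Portier, F., Sabourin, A. and Zhou, C. (2024). Tail inverse regression: dimension reduction for prediction of extremes. *Bernoulli* 30. arXiv:2108.01432.

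Bakry, D., Gentil, I. and Ledoux, M. (2014). *Analysis and Geometry of Markov Diffusion Operators*. Springer.

Bogachev, V., Kolesnikov, A. and Medvedev, K. (2005). Triangular transformations of measures. *Sb. Math.* 196.

Borell, C. (1974). Convex measures on locally convex spaces. *Ark. Mat.* 12.

Bouyrie, R. (2017). An unified approach to the junta theorem for discrete and continuous models. Preprint.

Brascamp, H. and Lieb, E. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22.

Chen, R. and Tropp, J. (2014). Subadditivity of matrix $\varphi$-entropy and concentration of random matrices. *Electron. J. Probab.* 19.

Cook, R. D. and Weisberg, S. (1991). Discussion of Li (1991). *J. Amer. Statist. Assoc.* 86.

De, A., Nadimpalli, S., O'Donnell, R. and Servedio, R. (2024). Sparsifying suprema of Gaussian processes. arXiv:2411.14664.

De, A., Nadimpalli, S. and Servedio, R. (2022). Convex influences. *ITCS 2022*. arXiv:2109.03107.

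Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23.

Engelke, S., Gnecco, N. and Sabourin, A. (2026). Extrapolation in statistical learning with extreme value theory. arXiv:2605.01909.

Falik, D. and Samorodnitsky, A. (2007). Edge-isoperimetric inequalities and influences. *Combin. Probab. Comput.* 16.

Friedgut, E. (1998). Boolean functions with low average sensitivity depend on few coordinates. *Combinatorica* 18.

Kahn, J., Kalai, G. and Linial, N. (1988). The influence of variables on Boolean functions. *FOCS 1988*.

Keller, N., Mossel, E. and Sen, A. (2012). Geometric influences. *Ann. Probab.* 40.

Kolesnikov, A. (2013). On Sobolev regularity of mass transport and transportation inequalities. *Theory Probab. Appl.* 57.

Ledoux, M. (1994). Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space. *Bull. Sci. Math.* 118.

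Li, K.-C. (1991). Sliced inverse regression for dimension reduction. *J. Amer. Statist. Assoc.* 86.

Nadimpalli, S. (2026). Optimal sparsification of Gaussian processes. Preprint (cited from memory).

Paouris, G. and Valettas, P. (2018). Dichotomies, structure, and concentration in normed spaces. *Adv. Math.* 332.

Prékopa, A. (1973). On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34.

Tikhomirov, K. (2018). Superconcentration, and randomized Dvoretzky's theorem for spaces with 1-unconditional bases. *J. Funct. Anal.* 274.

---

# Supplementary material

## A. Proof of Lemma 1

We follow a matrix entropy, in the sense of Chen and Tropp (2014), along the Ornstein–Uhlenbeck semigroup. Write
$$
\mathcal S=\mathbb E\big[|F|^2\log(1+|F|^2/\lambda)\big],\qquad \mathcal N=\mathbb E\big[|F|\,\|DF\|_*\big],\qquad \mathcal D=\mathbb E\|DF\|_F^2 .
$$
By Jensen's inequality it is enough to prove that $\mathcal S\le5M+6\mathcal N+16\mathcal D$.

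**The entropy and its derivative.** Let
$$
\chi(x)=(x+\lambda)\log(1+x/\lambda)-x,\qquad \rho_t=O_t(FF^\top),\qquad \Phi(t)=\mathbb E\,\mathrm{tr}\,\chi(\rho_t).
$$
The function $\Phi$ is continuous on $[0,\infty]$, and $\Phi(0)\ge\mathcal S-M$. Since $\chi(x)\le x$ on $[0,\lambda]$, we also have $\Phi(\infty)=\mathrm{tr}\,\chi(\mathbb EFF^\top)\le M$.

For $t>0$ the function $\rho_t$ is smooth with bounded derivatives. Put $\mathcal R_s=(\rho_t+sI_n)^{-1}$, so that $\chi'(\rho_t)=\int_\lambda^\infty(s^{-1}I_n-\mathcal R_s)\,ds$. Integration by parts gives
$$
-\Phi'(t)=\sum_{i=1}^d\mathbb E\int_\lambda^\infty\mathrm{tr}\big(\mathcal R_s\,\partial_i\rho_t\,\mathcal R_s\,\partial_i\rho_t\big)\,ds .
$$
Let $a=e^{-t}$ and $b=\sqrt{1-a^2}$, and let $x,G,G'$ be independent standard Gaussian vectors. Write $F_1=F(ax+bG)$ and $F_2=F(ax+bG')$, and let $DF_2$ be the Jacobian of $F$ at $ax+bG'$. There are two expressions for the derivative of $\rho_t$:
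$$
\partial_i\rho_t(x)=\frac ab\,\mathbb E_G\big[G_iF_1F_1^\top\big]=a\,\mathbb E_{G'}\big[\partial_iF_2\,F_2^\top+F_2\,\partial_iF_2^\top\big].
$$
We use one of them for each factor. With $w_s=\mathcal R_s(x)F_1$, this gives
$$
-\Phi'(t)=\frac{2a^2}{b}\,\mathbb E_{x,G'}\,\Theta,\qquad \Theta=\mathbb E_G\int_\lambda^\infty\langle w_s,F_2\rangle\,\langle w_s,DF_2\,G\rangle\,ds. \tag{A.1}
$$

**A symmetric kernel.** Since $\mathbb E_GF_1F_1^\top=\rho_t$,
$$
\mathbb E_G\int_\lambda^\infty w_sw_s^\top\,ds=\rho_t(\rho_t+\lambda I_n)^{-1}\preceq I_n. \tag{A.2}
$$
The kernel $k=\int_\lambda^\infty\langle\mathcal R_sF_1,F_2\rangle^2\,ds$ is symmetric in $(G,G')$. By (A.2) and $\|\mathcal R_s\|_{\rm op}\le1/s$,
$$
\mathbb E_Gk\le|F_2|^2,\qquad \mathbb E_{G'}k\le|F_1|^2,\qquad k\le|F_1|^2|F_2|^2/\lambda. \tag{A.3}
$$

**Bound on $\Theta$.** Fix $(x,G')$. We may assume $F_2\ne0$, since otherwise $\Theta=0$. Let $DF_2=\sum_i\tau_i\,p_iq_i^\top$ be a singular value decomposition, and set $c_i=\mathbb E_G[k\langle q_i,G\rangle^2]$. The Cauchy–Schwarz inequality in $(G,s)$, with (A.2) applied to each $p_i$, gives
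$$
\Theta\le\sum_i\tau_i\sqrt{c_i}.
$$
Let $\mathcal I=\{i:c_i>2|F_2|^2\}$ and
$$
h=\sum_{i\in\mathcal I}\Big(\tfrac14\langle q_i,G\rangle^2-\tfrac12\log2\Big).
$$
The $q_i$ are orthonormal, so $\mathbb E_Ge^h=1$. Young's inequality reads $kh\le k\log(k/|F_2|^2)+|F_2|^2e^h$. Taking expectations in $G$ and using (A.3),
$$
\frac14\sum_i\big(c_i-2|F_2|^2\big)_+\le\mathbb E_G[kh]\le\Omega:=|F_2|^2+\mathbb E_G\big[k\log(1+|F_1|^2/\lambda)\big].
$$
Since $\sqrt{c_i}\le\sqrt2\,|F_2|+(c_i-2|F_2|^2)_+^{1/2}$, we obtain
$$
\Theta\le\sqrt2\,|F_2|\,\|DF_2\|_*+2\,\|DF_2\|_F\sqrt\Omega .
$$
The second bound in (A.3) gives $\mathbb E\,\Omega\le M+\mathcal S$. Therefore
$$
\mathbb E\,\Theta\le\sqrt2\,\mathcal N+2\sqrt{\mathcal D(M+\mathcal S)} .
$$

**Conclusion.** We have $\int_0^\infty(a^2/b)\,dt=1$. Integrating (A.1) over $t$ yields
$$
\mathcal S-2M\le2\sqrt2\,\mathcal N+4\sqrt{\mathcal D(M+\mathcal S)}\le2\sqrt2\,\mathcal N+8\mathcal D+\tfrac12(M+\mathcal S).
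$$
As $F$ is bounded, $\mathcal S$ is finite, and rearranging gives the claim. $\square$

## B. Proof of Lemma 2

The argument uses the convexity of entropy along triangular maps, as in Bogachev, Kolesnikov and Medvedev (2005).

Let $e^{-W}$ and $e^{-W_0}$ be the Lebesgue densities of $\mu$ and $\gamma$, so that $\nabla^2W=I_d+H$. Under our assumptions the conditional distribution functions of $\mu$ are smooth with positive densities. Hence $T$ is a smooth diffeomorphism, and $DT$ is triangular with positive diagonal. The change of variables formula reads
$$
\log\det DT=W\circ T-W_0. \tag{B.1}
$$
The function $W$ grows at most quadratically. The map $T$ has moments of all orders under $\gamma$, and hence under any translate of $\gamma$. All the expectations below are therefore well defined.

Fix a unit vector $\theta$, and let $t>0$ and $\beta\in(0,1)$. Define
$$
T^t(x)=T(x+t\theta),\qquad \bar T=(1-\beta)T+\beta T^t .
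$$
The map $\bar T$ is triangular and increasing, hence injective. Thus $\int e^{-W\circ\bar T}\det D\bar T\,dx\le1$, and Jensen's inequality under $\gamma$ gives
$$
\mathbb E\big[\log\det D\bar T-W\circ\bar T+W_0\big]\le0 .
$$
By concavity of the logarithm, applied to each diagonal entry,
$$
\log\det D\bar T\ge(1-\beta)\log\det DT+\beta\log\det DT^t .
$$
Inserting (B.1) and using $\mathbb E[W_0(Z+t\theta)-W_0(Z)]=t^2/2$, we obtain
$$
\mathbb E\big[(1-\beta)\,W\circ T+\beta\,W\circ T^t-W\circ\bar T\big]\le\frac{\beta t^2}2 .
$$
The integrand is nonnegative because $W$ is convex. After division by $t^2$ it converges pointwise, as $t\to0$, to
$$
\tfrac12\,\beta(1-\beta)\,\big\langle\nabla^2W(T)\,\partial_\theta T,\partial_\theta T\big\rangle .
$$
Fatou's lemma, followed by $\beta\to0$, gives $\mathbb E\langle(I_d+H(T))\,\partial_\theta T,\partial_\theta T\rangle\le1$. Summing over an orthonormal basis completes the proof. $\square$
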